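# Uniform convergence of integral to real filling volumes by a geometric flow of circle-valued chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be an integral cycle in $\mathbb R^n$. By a theorem of Federer, the least mass of an integral current bounded by $\nu T$, divided by $\nu$, converges to the least mass of a real current bounded by $T$. We prove that the quotient of these two quantities tends to $1$ uniformly over all integral cycles, in every dimension and codimension. This determines the behaviour for large multiples asked about by R. Young. We reduce a real filling modulo $1$ and evolve it by a scale-invariant curvature flow. The flow gathers diffuse mass into sheets at almost no cost. A monotonicity formula shows that these sheets are flat at most scales, so that their multiplicities can be rounded.

## 1 Introduction

The *Plateau problem* for an integral $(k-1)$-cycle $T$ in $\mathbb R^n$ can be posed with integer or with real coefficients:
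$$
\operatorname{Fill}_{\mathbb Z}(T)=\inf\{\mathbb M(Y)\mid Y\in\mathcal I_k(\mathbb R^n),\ \partial Y=T\},\qquad
\operatorname{Fill}_{\mathbb R}(T)=\inf\{\mathbb M(S)\mid S\in\mathcal N_k(\mathbb R^n),\ \partial S=T\}.
$$
The second problem is the convex relaxation of the first, and its value is the best lower bound that a *calibration* can provide. The two values agree for $k\in\{1,n-1,n\}$. In general, Federer [7] proved
$$
\lim_{\nu\to\infty}\nu^{-1}\operatorname{Fill}_{\mathbb Z}(\nu T)=\operatorname{Fill}_{\mathbb R}(T)\tag{1.1}
$$
for each fixed $T$.

L. C. Young [19] found a curve in $\mathbb R^4$ whose double bounds less than twice as much area as the curve itself. Morgan [14] and White [16] did the same for higher multiples. By Morgan's examples, there is no $\nu$ at which the limit (1.1) is attained for all curves. The possible size of the discrepancy is the subject of [4, Problem 1.13]. For homology classes it is unbounded when the Riemannian metric varies, as shown by Liu [12].

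In Euclidean space, the closest earlier result is R. Young's inequality $\operatorname{Fill}_{\mathbb Z}(T)\le c(n,\nu)\operatorname{Fill}_{\mathbb Z}(\nu T)$ [20, Cor. 1.3]. He left open what happens for large $\nu$, and in particular whether $\operatorname{Fill}_{\mathbb Z}/\operatorname{Fill}_{\mathbb R}$ is bounded. Our primary result answers this with the sharp asymptotic constant:

*The quotient $\operatorname{Fill}_{\mathbb Z}(\nu T)/(\nu\operatorname{Fill}_{\mathbb R}(T))$ tends to $1$ as $\nu\to\infty$, at a rate which depends on $n$ but not on $T$.*

The difficulty is that $T$ may have structure at arbitrarily many scales. A real filling may then consist of layers with tiny multiplicities at all these scales. They have to be merged into sheets of multiplicity at least $1/\nu$, with a total loss that does not grow with the number of scales. A bound up to a constant factor does not achieve this, since the deformation theorem already loses such a factor at a single scale.

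Our starting point is the idea of Lohmann and Tonegawa [13]. They move a current by the curvature of a subadditive cost of its multiplicity, and they pay for the current swept out by the decrease of that cost. They also suggest that such a cost might be incorporated into Ilmanen's elliptic regularization [10]. We do this for the cost $\theta\mapsto\operatorname{dist}(\theta,\mathbb Z)$. We replace Ilmanen's exponential weight by a power, which makes the flow scale invariant and relates it to Anderson's minimal varieties in hyperbolic space [2].

Several other ingredients have known ancestors. The monotonicity formula is modelled on those of Allard [1] and Huisken [9]. Square sums of distances to planes go back to Jones [11], and their control by density increments to Naber and Valtorta [15]. Moving vertices into general position is Whitney's device [18]. We use R. Young's theorem once, for the modulus $2$.

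Section 2 states the results and describes the scheme. Section 3 collects notation and auxiliary facts. Sections 4 and 5 construct and analyze the flow. Section 6 proves a rough bound, which serves to absorb small errors. Section 7 proves the main theorem.

## 2 Main results and variational scheme

Throughout, $2\le k\le n-1$, and $T$ is an integral $(k-1)$-cycle in $\mathbb R^n$ with compact support.

**Theorem 2.1 (Uniform convergence).** *For every $\varepsilon>0$ there is $C=C(n,\varepsilon)$ such that*
$$
\nu\operatorname{Fill}_{\mathbb R}(T)\le\operatorname{Fill}_{\mathbb Z}(\nu T)\le\big((1+\varepsilon)\nu+C\big)\operatorname{Fill}_{\mathbb R}(T)
$$
*for all $T$ and all $\nu\in\mathbb N$.*

The first inequality is trivial. We do not give an explicit value of $C(n,\varepsilon)$. The case $\nu=1$ is established first.

**Proposition 2.2 (Rough bound).** *There is $C_0=C_0(n)\ge1$ with $\operatorname{Fill}_{\mathbb Z}(T)\le C_0\operatorname{Fill}_{\mathbb R}(T)$ for all $T$.*

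**Corollary 2.3 (Size and calibrations).** *For every $\varepsilon>0$ there is $\nu_0=\nu_0(n,\varepsilon)$ such that the following holds for all $T$.*

1. *$T$ has a real rectifiable filling of mass at most $(1+\varepsilon)\operatorname{Fill}_{\mathbb R}(T)$, carried by a set of $\mathcal H^k$-measure at most $\nu_0(1+\varepsilon)\operatorname{Fill}_{\mathbb R}(T)$.*
2. *If $Y$ is an area-minimizing integral current with $\partial Y=\nu T$ and $\nu\ge\nu_0$, then there is a closed flat cochain $\omega$ of comass at most $1$ with $\mathbb M(Y)\le(1+\varepsilon)\,\omega(Y)$.*

*Proof.* By Theorem 2.1, $\mathbb M(Y)\le(1+\varepsilon)\operatorname{Fill}_{\mathbb R}(\partial Y)$ for every such $Y$ if $\nu_0$ is large. For the first claim take $Y/\nu_0$ with $\nu=\nu_0$. The second follows from the Hahn–Banach theorem [7, Sec. 4]. ∎

Given a real filling $S$ of $T$, the scheme is as follows.

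- We reduce $S$ modulo $1$. This gives a cycle $A$, because $\partial S$ is integral.
- We let $A$ flow by minimizing $\int z^{-2}\,d\|\mathbf A\|$ among chains $\mathbf A$ in $\mathbb R^n\times(0,\infty)$ that start from $A$. The height $z$ is the length scale.
- We stop each part of $S$ with small multiplicity when its density reaches a threshold. The stopped current has almost the same mass.
- We round the stopped current. Near flat sheets we use level sets of the multiplicity of the sheet, and elsewhere polyhedral approximation.

## 3 Preliminaries

### 3.1 Basic definitions and notation

- $m=k+1$ and $d=n-k$.
- $p=(y,z)$ and $q=(x,s)$ denote points of $\mathbb R^n\times(0,\infty)$. The vertical unit vector is $e$, and $\pi(y,z)=y$. An affine plane is *vertical* if its direction contains $e$.
- $B_r(p)$ is a Euclidean ball, and $U(q,R)$ is a ball of the hyperbolic metric $z^{-2}|dp|^2$.
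- For $v=(j,x)\in\mathbb N_0\times\mathbb Z^n$ we set $r_v=2^j$ and $c_v=(r_vx,\frac32r_v)$, and define the *box* $Q_v=\{|y-r_vx|_\infty\le3r_v,\ r_v\le z\le4r_v\}$ of *level* $j$. The boxes cover $\{z\ge1\}$ with bounded overlap.
- The *weight* of a family of boxes is $\sum r_v^k$.
- $\mathbb M_\pi(\Sigma)=\int|\pi_\#\vec\Sigma|\,d\|\Sigma\|$ for a rectifiable $k$-current $\Sigma$ in $\mathbb R^{n+1}$. Note that $\mathbb M(\pi_\#\Sigma)\le\mathbb M_\pi(\Sigma)$.
- $\lesssim$ hides a constant depending only on $n$ and on the indicated subscripts.

### 3.2 Currents and circle-valued chains

For $N\in\mathbb N$ we equip $G=N^{-1}\mathbb Z/\mathbb Z$ with the norm $\operatorname{dist}(\cdot,\mathbb Z)$. We use compactness, rectifiability, slicing and the constancy theorem for $G$-chains [8], [6, 4.2.26]. The constant in the deformation theorem depends only on the dimension [17], and no constant below will depend on $N$. A $G$-chain of locally finite mass has a *representative*: a real rectifiable current with multiplicities in $[-\frac12,\frac12]$ and the same mass measure.

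**Theorem 3.1 (R. Young [20, Thm. 1.2], modulus 2).** *Every cellular cycle modulo $2$ in the unit grid of $\mathbb R^n$ is congruent to an integral cellular cycle whose mass is at most $c(n)$ times as large.*

**Assumption 3.2 (Polyhedral data).** $T$ is cellular in the unit grid with vertices $(\mathbb Z+\frac12)^n$. Further, $T=\partial S$ for a chain $S$ with coefficients in $N^{-1}\mathbb Z$ on the $k$-simplices $F_i$ of a finite simplicial complex. With $M=\mathbb M(S)$,

- (a) each $F_i$ meets $\lesssim\mathcal H^k(F_i)$ unit cubes;
- (b) the part of $\operatorname{supp}S$ in unit cubes meeting more than one $F_i$ has area at most $M$.

It suffices to prove Theorem 2.1 and Proposition 2.2 under this assumption, with $M$ in place of $\operatorname{Fill}_{\mathbb R}(T)$. Indeed, by the deformation theorem $T$ differs from a cellular cycle in a fine grid by the boundary of an integral current of arbitrarily small mass. By (1.1) and polyhedral approximation [6, 4.2.9, 4.2.21], that cycle has an almost optimal real filling which is polyhedral with rational coefficients. After rescaling the grid, (a) and (b) are achieved by a dilation with a large odd factor.

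We let $A$ be the $G$-cycle $S$ modulo $1$, and $\bar S=\sum\theta_i[F_i]$ its representative. Then $S-\bar S$ is integral and $\mathbb M(A)\le M$. We may assume $A\ne0$.

### 3.3 Generic simplices

Let $\mathbf R$ be a real rectifiable $m$-current in $\mathbb R^{n+1}$ and $\sigma$ an oriented $d$-simplex. We write $I(\mathbf R,\sigma)$ for their intersection number, and $|I|(\mathbf R,\sigma)$ for the sum of the absolute multiplicities at the intersection points. Both are defined for almost every $\sigma$, and
$$
\int|I|(\mathbf R,\sigma+p)\,dp\le\mathcal H^d(\sigma)\,\mathbb M(\mathbf R).\tag{3.1}
$$
If $\mathbf R$ represents a $G$-cycle in an open set, slicing gives $I(\mathbf R,\partial\tau)\in\mathbb Z$ for almost every $(d+1)$-simplex $\tau$ in that set.

Choose finitely many points independently and uniformly in given balls. A *test* concerns a simplex $\sigma$ spanned by some of these points. It comes with a scale $r$ and a convex set $Q$ of diameter at most $C_*r$, such that the balls of the vertices of $\sigma$ lie in $Q$ and have radii at least $r/10$. There are two types:

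- (T1) $\dim\sigma=d$, and $|I|(\mathbf R,\sigma)\le\Lambda r^{-m}\|\mathbf R\|(Q)$ for a given current $\mathbf R$;
- (T2) $\dim\sigma=d-1$, and $\operatorname{dist}(\sigma,L)>r/\Lambda$ for a given affine $m$-plane $L$.

**Lemma 3.3 (Choice of vertices).** *There is $\Lambda=\Lambda(n,C_*)$ such that, if every point occurs in at most $C_*$ tests, then all tests are passed with positive probability.*

*Proof.* Describe $\sigma$ by its first vertex and the edge vectors issuing from it. Their joint density is bounded at scale $r$, so we may estimate probabilities by averaging over translations. By (3.1) and Markov's inequality, (T1) fails with probability $\lesssim_{C_*}1/\Lambda$. The same holds for (T2), because the $r/\Lambda$-neighbourhood of the projection of $\sigma$ to $L^\perp\cong\mathbb R^d$ has measure $\lesssim_{C_*}r^d/\Lambda$. Each test is independent of all but $(d+1)C_*$ others. Now apply the Lovász local lemma [5]. ∎

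### 3.4 Rounding functions

For $\nu\in\mathbb N$ and irrational $\alpha\in(0,1)$ put
$$
g_{\nu,\alpha}(\theta)=\frac{\lfloor\nu\theta+\alpha\rfloor+\lfloor\nu\theta+1-\alpha\rfloor}{2\nu}\in\frac1{2\nu}\mathbb Z .
$$
This function is odd on $\mathbb Q$. It satisfies $g_{\nu,\alpha}(\theta+1)=g_{\nu,\alpha}(\theta)+1$ and $|g_{\nu,\alpha}(\theta)-\theta|\le1/(2\nu)$.

## 4 Geometric flow of the circle-valued cycle

Let $\mathcal K\subset\mathbb R^n$ be a cube containing $\operatorname{supp}S$. Minimize $\int z^{-2}d\|\mathbf B\|$ among $G$-chains $\mathbf B$ in $\mathcal K\times[2,\infty)$ with boundary $-A\times\{2\}$. The vertical cylinder has finite cost, so a minimizer exists by compactness. Projection onto $\mathcal K\times[2,\infty)$ does not increase the cost. Hence $\mathbf B$ also minimizes under all compactly supported perturbations in $\{z>0\}$ that preserve its boundary.

Let $\mathbf A$ be $\mathbf B$ plus the cylinder over $A$ between the heights $1$ and $2$, so that $\partial\mathbf A=-A\times\{1\}$. We write $\mathbf S$ for its representative, $\mu=\|\mathbf A\|$, $P(p)$ for the projection onto its tangent plane, and $e^\perp=P^\perp e$.

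**Proposition 4.1 (Motion law).** *For every $C^1$ vector field $X$ with compact support in $\{z>0\}$,*
$$
\Big|\int\Big(\operatorname{div}_PX-\frac{2\,e^\perp\cdot X}{z}\Big)\,d\|\mathbf B\|\Big|\le\int|X^\perp(y,2)|\,d\|A\|(y),\tag{4.1}
$$
*where $X^\perp$ is the component normal to $F_i\times\{2\}$. For bounded $C^1$ functions $\phi\ge0$ with $\nabla\phi\in L^1(\mu)$,*
$$
\int\Big(\frac{2\phi|e^\perp|^2}{z}-Pe\cdot\nabla\phi\Big)\,d\mu\le\int\phi(\cdot,1)\,d\|A\|.\tag{4.2}
$$
*In particular,*
$$
\int|e^\perp|^2\,\frac{d\mu}{z}\le M\qquad\text{and}\qquad\mu(\{z\le s\})\lesssim sM.\tag{4.3}
$$

*Proof.* Move $\mathbf B$ along $\pm z^2X$ and restore its boundary by adding the chain swept out by $A\times\{2\}$. The first order change of the cost gives (4.1).

Take $X=\phi\,\eta(z)e$ with a nonincreasing cutoff $\eta$. The term containing $\eta'$ has a favourable sign, so we may let $\eta\to1$. Adding the contribution of the cylinder gives (4.2). The choices $\phi=1$ and $\phi=\exp(-z/s)$ yield (4.3). ∎

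Inequality (4.2) plays the role of Brakke's inequality [3].

**Lemma 4.2 (Density bounds).**

1. *If $z(p)\ge4$ and $r\le z(p)/4$, then $\mu(B_r(p))\lesssim r^m$.*
2. *If $r\le r_0\le z(p)/4$, then $r^{-m}\mu(B_r(p))\lesssim r_0^{-m}\mu(B_{r_0}(p))+\sum'|\theta_i|$. The sum is over those $i$ for which $F_i\times[1,2]$ meets $B_{r_0}(p)$.*

*Proof.* For the first claim it suffices to consider small cubes on which $z$ varies by at most a factor $4$. After rescaling, let $h(t)$ be the mass of $\mathbf A$ in concentric cubes of side $t\in[1,2]$. For almost every $t$, the boundary of the restriction of $\mathbf A$ to the cube has mass $\lesssim h'(t)$.

Deform this cycle into a grid of side $\beta\in(0,1]$, at a cost $\lesssim\beta h'(t)$. Since $G$ has diameter at most $\frac12$, the resulting cellular cycle bounds a chain of mass $\lesssim\beta^{m}\beta^{-n-1}=\beta^{-d}$. Project both chains into the cube. Minimality gives $h\le C(\beta h'+\beta^{-d})$.

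If $h(1)\ge2C$, we may take $\beta=(2C/h)^{1/d}$ and get $h'\gtrsim h^{1+1/d}$ on $[1,2]$. Integration shows $h(1)\lesssim1$.

For the second claim, the cylinder contributes $\lesssim\sum'|\theta_i|$. For $\mathbf B$ we use Allard's monotonicity argument, testing (4.1) with radial fields about $p$. The curvature is at most $2/z\lesssim1/r_0$. If $h_i$ is the distance from $p$ to the plane of $F_i\times\{2\}$, the boundary term of that simplex contributes $\lesssim|\theta_i|\int_{h_i}^\infty h_ir^{-2}dr\le|\theta_i|$. ∎

## 5 Monotonicity of an averaged density

### 5.1 Pointwise estimates

We first modify $\mu$ near the initial height. For boxes of level at most $2$, let $a_v$ be $\mu(Q_v)$ plus the sum of $|\theta_i|$ over all $F_i$ meeting $\pi(Q_v)$. By (4.3) and Assumption 3.2(a), $\sum a_v\lesssim M$.

Fix a smooth $\zeta=\zeta(z)\in[0,1]$ with $\zeta=0$ for $z\le4$, $\zeta=1$ for $z\ge8$, and $|\zeta'|^2\lesssim\zeta$. Put
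$$
\mu_0=\sum_{\text{level}\le2}\min\{1,a_v\}\,\mathcal L^{n+1}\llcorner Q_v,\qquad
\mu^*=\zeta\mu+\mu_0,\qquad
\lambda=|e^\perp|^2\mu+\mu\llcorner\{z\le8\}+\mu_0 .
$$
Then $\mu^*(Q_v)\lesssim r_v^m$ for all $v$, and $\int z^{-1}d\lambda\lesssim M$.

Let $a\in\{n+2,n+3\}$. For $q=(x,s)$ with $s\ge1$ and $p=(y,z)$ set
$$
\rho=\frac{|y-x|}{s},\quad u=\frac zs,\quad w=(1+\rho^2)\Big(u+\frac1u\Big),\quad K=s^{-m}w^{-a},\quad\xi=P^\perp(p)\frac{(y-x,0)}{s}.
$$
Integrating in $p$, we define
$$
\Theta(q)=\int K\,d\mu^*,\qquad B(q)=\int\frac{\zeta K|\xi|^2}{1+\rho^2}\,d\mu,\qquad D(q)=\int w^2K\,d\lambda .
$$
These measure density, deviation from flatness, and dissipation. We add the index $a$ when it matters.

**Lemma 5.1 (Size of $\Theta$ and $D$).**

1. *$s|\nabla\Theta|+B\lesssim\Theta\lesssim\min\{1,Ms^{-k}\}$.*
2. *For every $\delta>0$ there are $R_0,\delta'>0$, depending only on $n$ and $\delta$, such that $\Theta(q)\ge\delta$ implies $\mu^*(U(q,R_0))\ge\delta's^m$. At each level, the boxes meeting $\{\Theta\ge\delta\}$ have weight $\lesssim M/\delta$.*
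3. $\displaystyle\int_{s\ge8}\frac D\Theta\,\frac{d\mu}{s}+\int_{s\ge4}D\,\frac{d\mu}{s}\lesssim M.$

*Proof.* We have $s|\nabla_qK|\lesssim K$ and $|\xi|\le\rho$. In particular, $\Theta$ varies by a bounded factor on each box.

The boxes at height $z$ contribute $\lesssim\max\{u^m,u^{m-n}\}(u+1/u)^{-a}$ to $\Theta(q)$. So the sum over all boxes is bounded, and its tail outside $U(q,R_0)$ is uniformly small for large $R_0$.

By (4.3), $\int(u+1/u)^{-a}d\mu^*\lesssim sM$. This gives $\Theta\lesssim Ms^{-k}$, and also $\sum\Theta(c_v)r_v^k\lesssim M$ for the sum over one level. The first two claims follow.

For the third, use $\mu(Q_v)\lesssim r_v^m\min_{Q_v}\Theta$ at levels $\ge3$ and $\mu(Q_v)\lesssim r_v^m$ at levels $\ge2$. Both integrals are then $\lesssim\int\sum_vr_v^{-1}w(c_v,p)^{2-a}\,d\lambda(p)$. Since $a-2\ge n\ge3$, the sum is $\lesssim1/z$. ∎

**Lemma 5.2 (Monotonicity formula).** *With $C=C(n)$,*
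$$
s\,\partial_s\Theta\ge B-CD,\qquad|s\nabla_x\Theta|^2\le C\,\Theta\,(B+D).\tag{5.1}
$$

*Proof.* Let $X=(y-x,z)$. By homogeneity, $s\partial_sK=-mK-X\cdot\nabla_pK$. Test (4.1) with $\zeta KX$, which vanishes near $z=2$ and decays at infinity. We obtain
$$
\int\zeta\,s\partial_sK\,d\mu=\int\Big(-\zeta P^\perp X\cdot\nabla_pK-\frac{2\zeta K\,e^\perp\cdot X}{z}+K\zeta'\,PX\cdot e\Big)d\mu .
$$
Here
$$
P^\perp X=s(\xi+ue^\perp),\qquad P^\perp\nabla_pK=K\Big(-\frac{2a\,\xi}{s(1+\rho^2)}+O\Big(\frac1z\Big)e^\perp\Big).
$$
By Young's inequality, the first two terms of the integrand add up to at least
$$
\zeta K\Big(\frac{|\xi|^2}{1+\rho^2}-Cw^2|e^\perp|^2\Big).
$$
On the support of $\zeta'$ we have $|X|\lesssim w^2$. So the last term and the contribution of $\mu_0$ are $O(D)$. This proves the first inequality.

Next test (4.1) with $\zeta K$ times a constant horizontal vector. This gives
$$
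\nabla_x\Theta=-\pi\int\mathbf n\,d\mu+O\Big(\frac{\min\{\Theta,D\}}s\Big),\qquad\mathbf n=\frac{2\zeta Ke^\perp}{z}+P^\perp\nabla_p(\zeta K).\tag{5.2}
$$
The vector $\mathbf n$ is normal to $P(p)$, and
$$
s|\mathbf n|\lesssim K\Big(\frac{\zeta|\xi|}{1+\rho^2}+\zeta^{1/2}w|e^\perp|\Big).
$$
The second inequality follows by Cauchy–Schwarz. ∎

### 5.2 Cost of a density cutoff

The next statement says that almost no mass crosses a slowly varying threshold twice.

**Proposition 5.3 (Efficient stopping).** *Let $f:[0,\infty)\to[0,1]$ be nondecreasing and $C^1$, with $f'$ bounded and $tf'(t)\le\kappa\le1$. Put $\chi=f(\Theta)$ and $\chi_0=\chi(\cdot,1)$. Then*
$$
\int\big(|\partial_z\chi|+|e^\perp||\nabla_y\chi|\big)\,d\mu\le\int(1-\chi_0)\,d\|A\|+C\sqrt\kappa\,M,\qquad\int f'(\Theta)B\,\frac{d\mu}z\le CM,
$$
*where $C=C(n)$.*

*Proof.* Put $I_1=\int|\partial_z\chi|\,d\mu$ and $I_2=\int|e^\perp||\nabla_y\chi|\,d\mu$. Both are finite by Lemma 5.1(1) and (4.3).

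By Lemma 5.1(1), the inequalities (5.1) remain true with $\tilde D=\min\{D,\Theta\}$ in place of $D$, for a larger $C$. Lemma 5.1(3) and (4.3) give $\int f'(\Theta)\tilde D\,z^{-1}d\mu\lesssim\kappa M$. Hence
$$
\int(\partial_z\chi)_-\,d\mu\lesssim\kappa M,\qquad\int f'(\Theta)B\,\frac{d\mu}z\le I_1+C\kappa M.
$$
By the second inequality in (5.1), Cauchy–Schwarz and (4.3),
$$
I_2\lesssim(\kappa M)^{1/2}(I_1+\kappa M)^{1/2}.
$$
Now write $\partial_z\chi=Pe\cdot\nabla\chi+|e^\perp|^2\partial_z\chi+e^\perp\cdot\nabla_y\chi$. We have $|\nabla\chi|\lesssim\kappa/z$. Inequality (4.2) with $\phi=1-\chi$ therefore yields
$$
I_1\le\int(1-\chi_0)\,d\|A\|+C\kappa M+I_2 .
$$
It follows first that $I_1\lesssim M$, and then that $I_2\lesssim\sqrt\kappa M$. ∎

Since $\Theta$ is bounded, the choice $f(t)=t/(1+t)$ gives
$$
\int\Big(\frac Bz+|\partial_z\Theta|\Big)\,d\mu\lesssim M.\tag{5.3}
$$

**Corollary 5.4 (Approximation by vertical planes).** *Let $R\ge1$ and $\delta>0$. For every $v$ with $U(c_v,R)\subset\{z>8\}$ and $\mu(U(c_v,R))\ge\delta r_v^m$ there is a vertical $m$-plane $L_v$ such that the numbers*
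$$
\beta_v=r_v^{-m-2}\int_{U(c_v,R)}\operatorname{dist}(\cdot,L_v)^2\,d\mu
$$
*satisfy $\sum_v\beta_vr_v^k\lesssim_RM/\delta$.*

*Proof.* Write $U=U(c_v,R)$. Through each $p\in U$ take a vertical plane whose direction is within $C|e^\perp(p)|$ of $P(p)$. Its distance from $q\in U$ is $\lesssim_Rr_v(|\xi|+|e^\perp(p)|)$. Averaging over $p$ with respect to $\mu\llcorner U$ and using $\mu(U)\lesssim_Rr_v^m$, we find a plane with
$$
\beta_vr_v^k\lesssim_R\delta^{-1}\int_U(B+|e^\perp|^2)\,\frac{d\mu}z.
$$
Sum over $v$, using (4.3) and (5.3). ∎

From now on, $\Theta$, $D$ and $K$ refer to $a=n+3$.

**Lemma 5.5 (Tangential gradient).** *We have $\int|P\nabla\Theta|\,d\mu\lesssim M$.*

*Proof.* By (5.3) and Lemma 5.1(1), it suffices to estimate $P(q)\nabla_x\Theta$ for $s\ge8$. Since $\mathbf n$ is normal to $P(p)$,
$$
|P(q)\pi\mathbf n|\le\big(|P(q)P^\perp(p)|+|e^\perp(p)|\big)|\mathbf n|.
$$
So (5.2) gives
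$$
s|P(q)\nabla_x\Theta|\lesssim B_{n+2}+D+\int\zeta K\,|P(q)P^\perp(p)|^2\,d\mu(p).
$$
For fixed $p$, test (4.1) in the variable $q$ with $\zeta(s)^2Ks^{-1}P^\perp(p)(q-p)$. After absorbing the mixed term we get
$$
\int\zeta(s)^2K\,|P(q)P^\perp(p)|^2\,\frac{d\mu(q)}s\lesssim\int_{s\ge4}K\big(|\xi|^2+w^2|e^\perp(p)|^2+|e^\perp(q)|^2\big)\frac{d\mu(q)}s .
$$
Integrate against $\zeta\,d\mu(p)$. The right-hand side becomes $\lesssim\int_{s\ge4}(B_{n+2}+D+\Theta|e^\perp|^2)s^{-1}d\mu$. This is $\lesssim M$ by (5.3), Lemma 5.1(3) and (4.3). ∎

### 5.3 Real coefficients at small density

**Lemma 5.6 (No integer boundary).** *There is $\delta_*=\delta_*(n)>0$ such that $\partial\mathbf S=-\bar S\times\{1\}$ near $\{\Theta<\delta_*\}$. Moreover, $|\theta_i|\lesssim\Theta(y,1)$ whenever $y\in F_i$ and $\Theta(y,1)<\delta_*$.*

*Proof.* Let $\Theta(p)<\delta_*$. If $z(p)\ge12$, apply Lemma 4.2(2) with $r_0=z(p)/4$. Otherwise $B_{1/4}(p)\cap\{z\ge1\}$ lies in a box of level at most $2$ with $a_v\lesssim\Theta(p)$, and we take $r_0=1/4$. This proves the last assertion. It also shows
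$$
\mu(B_r(p))\lesssim\delta_*r^m\qquad\text{for }r\le1/4.\tag{5.4}
$$

Let $O$ be a small ball in $\{\Theta<\delta_*,\ z>1\}$, and fix a $(d+1)$-simplex $\tau$. We claim that $I(\mathbf S,\partial\tau')=0$ for almost every translate $\tau'\subset O$ of $\tau$. Averaging against smooth functions of the translation and letting $\tau$ shrink then gives $\partial\mathbf S=0$ in $O$. This suffices, since $\mathbf S$ is a cylinder for $z<2$.

Write $\mathbf S=\mathbf S_0+\mathbf S_1$ in $O$, where $\mathbf S_0$ is a finite sum of $C^1$ discs with constant multiplicities and $\mathbb M(\mathbf S_1)$ is arbitrarily small. For almost every $\tau'$, the set $\partial\tau'$ misses the rims of these discs.

Subdivide $\tau'$ regularly into simplices of diameter about $r$, and move each vertex randomly by at most $r$. By Lemma 3.3 we can arrange that all $d$-faces pass (T1) for both $\mathbf S$ and $\mathbf S_1$. Call the perturbed chain $\tau_r$.

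By (5.4), the intersection number of $\mathbf S$ with the boundary of each simplex of $\tau_r$ is an integer of size $\lesssim\delta_*$. It vanishes if $\delta_*$ is small, so $I(\mathbf S,\partial\tau_r)=0$. For small $r$ we also have $I(\mathbf S_0,\partial\tau_r)=I(\mathbf S_0,\partial\tau')$. Therefore
$$
|I(\mathbf S,\partial\tau')|\le|I|(\mathbf S_1,\partial\tau')+C(\tau)\liminf_{r\to0}r^{-m}\|\mathbf S_1\|\big(\{\operatorname{dist}(\cdot,\partial\tau')\le Cr\}\big).
$$
By (3.1) and Fatou's lemma, the integral of the right-hand side over all translates is $\lesssim_\tau\mathbb M(\mathbf S_1)$. The claim follows. ∎

## 6 Proof of Proposition 2.2: rough bound

**STEP 1 (Choice of simplices).** Fix $R=R(n)$ with $Q_v\subset U(c_v,R)$. Call $v$ *low* if $U(c_v,R)$ meets $\{z\le8\}$. Call the other indices *light* if $\mu(Q_v)<c_0r_v^m$, and *heavy* otherwise. The constant $c_0$ is chosen below. By (4.3), there is a level $J$ all of whose indices are light.

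Place a vertex $v$ uniformly at random in $B_{r_v/10}(c_v)$, for every $v$ of level at most $J$. We say that a simplex is *based at* $v=(j,x)$ if its vertices are of the form $(j,x')$ or $(j+1,\lfloor x'/2\rfloor)$ with $|x'-x|_\infty\le1$. Such a simplex lies in $Q_v$. Simplices with a repeated vertex count as zero.

For each of the finitely many $Q_v$ meeting $\mathcal K\times\mathbb R$, we impose these tests on all simplices based at $v$:

- (T1) for $\mathbf S$;
- if $v$ has level $0$, (T1) for the cylinder $[1,2]\times S$;
- if $v$ is heavy, (T2) for the plane $L_v$ from Corollary 5.4, and (T1) for $\mathbf S\llcorner\{\operatorname{dist}(\cdot,L_v)>r_v/\Lambda\}$.

The number of tests per vertex is bounded in terms of $n$. So $\Lambda=\Lambda(n)$ in Lemma 3.3, and we set $c_0=1/(4(d+2)\Lambda)$. Fix vertices in general position that pass all tests.

Let $e_v=r_v^{-m}\mu(Q_v)$ for low $v$, $e_v=0$ for light $v$, and $e_v=\beta_v$ for heavy $v$. Then $\sum e_vr_v^k\lesssim M$.

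**STEP 2 (The rounding defect).** For irrational $\alpha\in(\frac14,\frac12)$ let $f_\alpha(\theta)=\theta-g_{1,\alpha}(\theta)$. This function is $1$-periodic, odd on $\mathbb Q$, and equal to $\theta$ on $[-\frac14,\frac14]$. Moreover,
$$
|f_\alpha(\theta)|\le2|\theta|,\qquad\int|f_\alpha(\theta)-f_\alpha(\theta')|\,d\alpha\lesssim\operatorname{dist}(\theta-\theta',\mathbb Z).
$$
Define the $d$-cochain $\omega_\alpha(\sigma)=f_\alpha(I(\mathbf S,\sigma))$ and its coboundary $\Delta_\alpha(\tau)=\omega_\alpha(\partial\tau)$. Since $I(\mathbf S,\partial\tau)\in\mathbb Z$, the values of $\Delta_\alpha$ lie in $\frac12\mathbb Z$. We claim that
$$
\int|\Delta_\alpha(\tau)|\,d\alpha\lesssim e_v\qquad\text{for all }(d+1)\text{-simplices }\tau\text{ based at }v.\tag{6.1}
$$
Let $\vartheta_0,\dots,\vartheta_{d+1}$ be the intersection numbers of $\mathbf S$ with the oriented faces of $\tau$. Their sum is an integer.

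For low $v$, (6.1) follows from (T1). For light $v$ we have $\sum|\vartheta_i|<\frac14$, so $\Delta_\alpha(\tau)=\sum\vartheta_i=0$.

Let $v$ be heavy. Project along $L_v$ onto $\mathbb R^d$, sending $L_v$ to $0$. By (T2), the images of all $(d-1)$-faces miss the closed ball of radius $r_v/\Lambda$ about $0$. So a $d$-face that comes within $r_v/\Lambda$ of $L_v$ meets $L_v$. The preimage of $L_v$ in the simplex $\tau$ is convex and misses the $(d-1)$-skeleton. It is therefore empty or a segment, and it meets at most two $d$-faces.

After renumbering, (T1) and Chebyshev's inequality give $\sum_{i\ge2}|\vartheta_i|\lesssim\beta_v$. Hence also $\operatorname{dist}(\vartheta_0+\vartheta_1,\mathbb Z)\lesssim\beta_v$. Now (6.1) follows from
$$
\Delta_\alpha(\tau)=f_\alpha(\vartheta_0)-f_\alpha(-\vartheta_1)+\sum_{i\ge2}f_\alpha(\vartheta_i).
$$

**STEP 3 (Summation over scales).** Triangulate $\mathbb R^n$ in the standard way, by the simplices $\sigma=[x_0,\dots,x_l]$ with $x_i\in\mathbb Z^n$ and $x_0\le\dots\le x_l\le x_0+(1,\dots,1)$ coordinatewise. Put $v_i^j=(j,\lfloor x_i/2^j\rfloor)$ and
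$$
\sigma_j=[v_0^j,\dots,v_l^j],\qquad h_j\sigma=\sum_i(-1)^i[v_0^j,\dots,v_i^j,v_i^{j+1},\dots,v_l^{j+1}].
$$
Then $\partial h_j\sigma+h_j\partial\sigma=\sigma_{j+1}-\sigma_j$, and the simplices of $h_j\sigma$ are based at $v_0^j$. For $d$-simplices define
$$
b_\alpha(\sigma)=\sum_{j<J}\Delta_\alpha(h_j\sigma)\in\tfrac12\mathbb Z.
$$
Since $\Delta_\alpha$ is a coboundary and vanishes at level $J$, we get $b_\alpha(\partial\tau)=-\Delta_\alpha(\tau_0)$.

If $h_j\sigma\ne0$, then $\sigma_j$ has $d+1$ distinct vertices. So at least $d$ coordinates of $x_0$ are congruent to $-1$ modulo $2^j$. For given $v_0^j=v$ this leaves $\lesssim2^{j(n-d)}=r_v^k$ choices of $\sigma$. By (6.1), there is an $\alpha$ with
$$
\sum_\sigma|b_\alpha(\sigma)|\lesssim\sum_ve_vr_v^k\lesssim M.
$$

**STEP 4 (An integral filling).** Define
$$
c(\sigma)=I([1,2]\times S,\sigma_0)-\omega_\alpha(\sigma_0)-b_\alpha(\sigma).
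$$
Since $\sigma_0\subset\{1<z<2\}$ and $S-\bar S$ is integral, $c$ takes values in $\frac12\mathbb Z$. By (T1) and STEP 3, $\sum|c(\sigma)|\lesssim M$. Moreover,
$$
c(\partial\tau)=I([1,2]\times S,\partial\tau_0)=\pm I([1,2]\times T,\tau_0).
$$
Sum this identity over the simplices of a $(d+1)$-dimensional unit cube of the grid $\mathbb Z^n$. The vertices were moved by at most $\frac1{10}$. So the right-hand side becomes, up to the sign of duality, the coefficient of $T$ on the dual face.

Hence the cubical $k$-chain $Y$ dual to $2c$, suitably oriented, is integral, with $\partial Y=2T$ and $\mathbb M(Y)\lesssim M$. Theorem 3.1 provides an integral cycle $Y'\equiv Y$ modulo $2$ with $\mathbb M(Y')\lesssim M$. Then $(Y-Y')/2$ is an integral filling of $T$ of mass $\lesssim M$. ∎

## 7 Proof of Theorem 2.1: uniform convergence

Fix $\nu\in\mathbb N$. For the boundary $Z$ of a normal $k$-current in $\mathbb R^n$ define
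$$
\mathcal F(Z)=\inf\Big\{\mathbb M(Y)+C_0\mathbb M(Y')\ \Big|\ Y\in\tfrac1{2\nu}\mathcal I_k,\ Y'\in\mathcal N_k,\ \partial(Y+Y')=Z\Big\}.
$$
This functional is subadditive, and $\mathcal F\le C_0\operatorname{Fill}_{\mathbb R}$. Proposition 2.2, applied to the integral cycle $2\nu\,\partial Y'$, gives
$$
\operatorname{Fill}_{\mathbb Z}(2\nu T)\le2\nu\,\mathcal F(T).\tag{7.1}
$$

**Lemma 7.1 (Rounding at one scale).** *Let $\varepsilon'>0$, and let $\Gamma$ be a normal $k$-current supported in a ball of radius $r$ in $\mathbb R^n$. Then*
$$
\mathcal F(\partial\Gamma)\le\mathbb M(\Gamma)+\varepsilon'\big(\mathbb M(\Gamma)+r\,\mathbb M(\partial\Gamma)\big)+C(n,\varepsilon')\,r^k/\nu .
$$

*Proof.* Let $r=1$. The currents in the closed unit ball with $\mathbb M(\Gamma)+\mathbb M(\partial\Gamma)\le1$ form a compact set in the flat norm [6, 4.2.17]. Use polyhedral approximation [6, 4.2.24] and lower semicontinuity of mass. They provide finitely many real polyhedral chains such that each $\Gamma$ in this set has one of them, $\Gamma'$, within flat distance $\varepsilon'/(2C_0)$, with $\mathbb M(\Gamma')\le\mathbb M(\Gamma)+\varepsilon'/2$.

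For general $\Gamma$, multiply by $\mathbb M(\Gamma)+\mathbb M(\partial\Gamma)$. Then round the coefficients of $\Gamma'$ towards zero, to multiples of $1/(2\nu)$. The remainder has mass at most $C(n,\varepsilon')/\nu$. ∎

*Proof of Theorem 2.1.* Let $\varepsilon\in(0,1)$.

**STEP 1 (Stopping the light part).** Choose $\kappa$ and $\delta_1\le\delta_*$ small in terms of $n$ and $\varepsilon$. Choose $\delta\in(0,\delta_1)$ and a function $f$ as in Proposition 5.3 with $f=0$ on $[0,\delta]$ and $f=1$ on $[\delta_1,\infty)$. This is possible once $\log(\delta_1/\delta)$ is large compared with $1/\kappa$. Then $\chi=f(\Theta)$ has compact support in $\{z\ge1\}$.

For almost every $t\in(0,1)$, Lemma 5.6 shows that
$$
\partial(\mathbf S\llcorner\{\chi\le t\})=\Sigma_t-(\bar S\llcorner\{\chi_0\le t\})\times\{1\},
$$
where $\Sigma_t$ is the slice of $\mathbf S$ along $\{\chi=t\}$. Taking boundaries and projecting, we find
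$$
T=\partial S_t+\partial\pi_\#\Sigma_t,\qquad S_t=S-\bar S\llcorner\{\chi_0\le t\}.\tag{7.2}
$$

Let $\vec{\mathbf S}$ be the orienting $m$-vector. We have $|\pi_\#\vec{\mathbf S}|=|e^\perp|$, and hence
$$
|\pi_\#(\vec{\mathbf S}\llcorner d\chi)|\le|\partial_z\chi|+|e^\perp||\nabla_y\chi|.
$$
The coarea formula and Proposition 5.3 give
$$
\int_0^1\mathbb M_\pi(\Sigma_t)\,dt\le\int(1-\chi_0)\,d\|A\|+C\sqrt\kappa M.
$$
The currents $S$ and $\bar S$ differ only where $S$ has multiplicity at least $\frac12$ in absolute value. Also $|\theta_i|\lesssim\delta_1$ wherever $\chi_0<1$, by Lemma 5.6. Therefore
$$
\int_0^1\mathbb M(S_t)\,dt+\int(1-\chi_0)\,d\|A\|\le(1+C\delta_1)M.
$$
By the choice of $\kappa$ and $\delta_1$,
$$
\int_0^1\big(\mathbb M(S_t)+\mathbb M_\pi(\Sigma_t)\big)\,dt\le(1+\varepsilon)M.\tag{7.3}
$$
Lemma 5.5 and the bound $|\nabla\chi_0|\lesssim1$ yield a constant $C_1=C_1(n,\varepsilon)$ with
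$$
\int_0^1\big(\mathbb M(\Sigma_t)+\mathbb M(\partial\Sigma_t)\big)\,dt\le C_1M.\tag{7.4}
$$

The multiplicity of $S_t$ is an integer outside $\operatorname{supp}S\cap\{\chi_0>t\}$. This set has area $\lesssim M/\delta$, by Lemma 5.1(2) and Assumption 3.2(b). Rounding towards zero on each $F_i$ gives
$$
\mathcal F(\partial S_t)\le\mathbb M(S_t)+CM/(\delta\nu).\tag{7.5}
$$
It remains to round $\Sigma=\Sigma_t$. It is supported in $\{\Theta\ge\delta\}$.

**STEP 2 (A manifold near the flat part).** Take $R_0$ and $\delta'$ from Lemma 5.1(2). We use radii $R_1$, $R_2=R_1+3$ and $R=10R_2+R_0$, where $R_1=R_1(n,R_0)$ is fixed below. We also use a small number $\eta>0$. The symbol $o(1)$ denotes quantities that tend to zero with $\eta$, uniformly in all data except $n$ and $\varepsilon$.

Call a point $q=(x,s)$ with $\Theta(q)\ge\delta$ *good* if $U(q,R)\subset\{z>16\}$ and there is a vertical $m$-plane $L_q$ with
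$$
\int_{U(q,R)}\operatorname{dist}(\cdot,L_q)^2\,d\mu\le\eta\,s^{m+2}.
$$
Call it *bad* otherwise. Let $\ell$ be the hyperbolic distance from the set of bad points. If there are none, let $\ell$ be a sufficiently large constant.

Apply Corollary 5.4 with a slightly larger radius, and Lemma 5.1(2) at the lowest levels. We find that the boxes containing bad points have weight $\lesssim_{\varepsilon,\eta}M$. Consequently,
$$
\text{for every }b,\text{ the boxes meeting }\{\ell\le b\}\text{ have weight }\lesssim_{\varepsilon,\eta,b}M.\tag{7.6}
$$

Let $q$ be good and let $\Pi_q$ be the orthogonal projection onto the affine plane $L_q$. Since $\mu(U(q,R_0))\ge\delta's^m$, we have $\operatorname{dist}(q,L_q)\lesssim_{R_0}s$ for small $\eta$. So we can fix $R_1$ such that $\Pi_q$ moves each point of $U(q,2)$ by a hyperbolic distance at most $R_1-1$.

If $q$ and $q'$ are good and at hyperbolic distance at most $3R_2$, then $L_q$ and $L_{q'}$ are $o(1)$-close at scale $s$. Indeed, a subset of $U(q,R_0)$ of measure at least $\delta's^m/2$ lies within $o(1)s$ of both planes. By Lemma 4.2(1), this subset cannot lie in a thin neighbourhood of an $(m-1)$-plane.

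Choose a maximal $1$-separated set of good points $q$, and let $O=\bigcup U(q,R_2)$. Take smooth functions $\phi_q\ge0$ supported in $U(q,2R_2)$, with sum $1$ on $O$ and scale-invariant bounds on their derivatives. Let $E(p)$ be the orthogonal projection of rank $d$ nearest to $\sum_q\phi_q(p)P^\perp_{L_q}$. Define
$$
\mathcal M=\Big\{p\in O\ \Big|\ E(p)\sum_q\phi_q(p)\,(p-\Pi_q(p))=0\Big\}.
$$
On $U(q,R_2)$, the map defining $\mathcal M$ is $o(1)$-close to $\mathrm{id}-\Pi_q$ in the scale-invariant $C^1$ norm. It vanishes if and only if its component normal to $L_q$ vanishes. By the implicit function theorem, $\mathcal M$ is a smooth $m$-manifold, given near each $q$ by a graph over $L_q$ of scale-invariant $C^1$ norm $o(1)$.

For $p\in U(q,2)$, let $\Phi(p)$ be the unique point of $\mathcal M\cap(p+\operatorname{im}E(p))$ near $\Pi_q(p)$. By uniqueness this does not depend on $q$. The map $\Phi$ is smooth near all good points and moves points by a hyperbolic distance at most $R_1$. It satisfies $|D\Phi-D\Pi_q|=o(1)$. Since $L_q$ is vertical, $D\Pi_q$ commutes with $\pi$. Hence
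$$
\mathbb M_\pi(\Phi_\#\Sigma')\le\mathbb M_\pi(\Sigma')+o(1)\,\mathbb M(\Sigma')\tag{7.7}
$$
for every restriction $\Sigma'$ of $\Sigma$ to a Borel subset of $\{\ell>1\}$.

**STEP 3 (Rounding on the manifold).** Put
$$
\mathbf H=\Phi_\#(\mathbf A\llcorner\{\chi>t,\ \ell>1\}),\qquad\Gamma=\Phi_\#(\Sigma\llcorner\{\ell>1\}).
$$
In the open subset $\mathcal M'=\mathcal M\cap\{\ell>R_1+1\}$, the real current $\Gamma$ is a cycle, and its reduction modulo $1$ is $-\partial\mathbf H$.

Let $\mathcal O\subset\mathcal M'$ be an oriented coordinate ball. There $\Gamma=\partial(\theta[\mathcal O])$ for a $BV$ function $\theta$ with values in $N^{-1}\mathbb Z$. By the constancy theorem we can normalize $\theta$ so that $\theta[\mathcal O]\equiv-\mathbf H$ modulo $1$. Then $\theta$ is unique up to an integer constant, and it changes sign with the orientation.

The function $g_{\nu,\alpha}(\theta)-\theta$ is odd and $1$-periodic in $\theta$. So the local currents $(g_{\nu,\alpha}(\theta)-\theta)[\mathcal O]$ agree on overlaps. They define an $m$-current $W_\alpha$ in $\mathcal M'$, supported in $\operatorname{supp}\mathbf H$, with multiplicity at most $1/(2\nu)$. No orientability of $\mathcal M'$ is needed for this.

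The cycle $\Gamma_\alpha=\Gamma+\partial W_\alpha$ is locally a sum of boundaries of superlevel sets of $\theta$, each with coefficient $1/(2\nu)$. By the $BV$ coarea formula, it has finite mass for almost every $\alpha$, and for every Borel set $\mathcal E\subset\mathcal M'$,
$$
\int_0^1\mathbb M_\pi(\Gamma_\alpha\llcorner\mathcal E)\,d\alpha\le\mathbb M_\pi(\Gamma\llcorner\mathcal E).\tag{7.8}
$$

Let $J\ge1$ and $b\in(R_1+2,R_1+2+J)$. Split $\Sigma=\Sigma^1+\Sigma^2$, where
$$
\Sigma^1=\Sigma\llcorner\{\ell>1,\ \ell\circ\Phi>b\}.
$$
Then $\Phi_\#\Sigma^1=\Gamma\llcorner\{\ell>b\}$. We write $\operatorname{Avg}$ for the average over $\alpha\in(0,1)$ and $b$. Since $|\nabla(\ell\circ\Phi)|\lesssim_\varepsilon1/z$, slicing gives
$$
\operatorname{Avg}\int z\,d\|\partial\Sigma^1\|\lesssim_\varepsilon\mathbb M(\Sigma)/J.\tag{7.9}
$$

We compare $\partial\Sigma^1$ with the boundary of $\Gamma_\alpha\llcorner\{\ell>b\}$, which for almost all parameters is an integral current divided by $2\nu$. The difference is the boundary of a sum of two real currents.

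- The first is the affine homotopy from $\partial\Sigma^1$ to $\Phi_\#\partial\Sigma^1$. Its mass is $\lesssim_\varepsilon\int z\,d\|\partial\Sigma^1\|$.
- The second is the slice of $W_\alpha$ along $\{\ell=b\}$. We have $\mathcal H^m(\operatorname{supp}\mathbf H\cap Q_v)\lesssim_\varepsilon r_v^m$ and $|\nabla\ell|\le1/z$. So by (7.6) its average mass is $\lesssim_{\varepsilon,\eta,J}M/\nu$.

Together with (7.7), (7.8) and (7.9), this yields
$$
\operatorname{Avg}\mathcal F(\partial\pi_\#\Sigma^1)\le\operatorname{Avg}\mathbb M_\pi(\Sigma^1)+\Big(o(1)+\frac{C(n,\varepsilon)}J\Big)\mathbb M(\Sigma)+C(n,\varepsilon,\eta,J)\frac M\nu.\tag{7.10}
$$

**STEP 4 (Rounding near the bad points).** The current $\Sigma^2$ is supported in $\{\ell\le2R_1+2+J\}$. Take a Lipschitz partition of unity $(\phi_v)$ of $\{z\ge1\}$ subordinate to the boxes, with $|\nabla\phi_v|\lesssim1/r_v$. Apply Lemma 7.1 to each nonzero $\pi_\#(\phi_v\Sigma^2)$. The sum of the numbers $r_v^k$ is controlled by (7.6). Further, $\partial\Sigma^2=\partial\Sigma-\partial\Sigma^1$, and $\partial\Sigma$ lies in $\{z=1\}$. Hence
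$$
\mathcal F(\partial\pi_\#\Sigma^2)\le\mathbb M_\pi(\Sigma^2)+C\varepsilon'\Big(\mathbb M(\Sigma)+\mathbb M(\partial\Sigma)+\int z\,d\|\partial\Sigma^1\|\Big)+C(n,\varepsilon,\eta,J,\varepsilon')\frac M\nu.\tag{7.11}
$$

**STEP 5 (Final estimates).** Choose $J$ large and $\eta,\varepsilon'$ small, depending only on $n$ and $\varepsilon$. We have $\mathbb M_\pi(\Sigma^1)+\mathbb M_\pi(\Sigma^2)=\mathbb M_\pi(\Sigma)$. So (7.9), (7.10) and (7.11) give, for almost every $t$,
$$
\mathcal F(\partial\pi_\#\Sigma_t)\le\mathbb M_\pi(\Sigma_t)+\frac\varepsilon{C_1}\big(\mathbb M(\Sigma_t)+\mathbb M(\partial\Sigma_t)\big)+C(n,\varepsilon)\frac M\nu .
$$
Add (7.5), use (7.2), and integrate in $t$. By (7.3) and (7.4),
$$
\mathcal F(T)\le(1+2\varepsilon)M+C(n,\varepsilon)M/\nu .
$$
In view of (7.1), this proves the theorem for even multiples, after renaming $\varepsilon$. For odd multiples use
$$
\operatorname{Fill}_{\mathbb Z}((2\nu+1)T)\le\operatorname{Fill}_{\mathbb Z}(2\nu T)+\operatorname{Fill}_{\mathbb Z}(T)
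$$
and Proposition 2.2. ∎
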